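\documentclass[11pt, reqno]{amsart}

\usepackage{amsmath, amsfonts, amsthm, amssymb}
\usepackage{url}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Int}{\operatorname{Int}}

\begin{document}

\title{A Weinstein domain containing every orientable three-manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a six-dimensional Weinstein domain in which every closed connected orientable three-manifold embeds as an exact Lagrangian. It follows that one smooth projective threefold contains all of these manifolds as Lagrangians. The construction also gives a Legendrian two-sphere that is filled by every punctured orientable three-manifold and, in each even dimension at least ten, a Weinstein domain whose closed exact Lagrangians realize all finitely presented groups. The main ingredient is a fillable Legendrian link with an exact Lagrangian cobordism of positive genus to itself.
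\end{abstract}

\maketitle

\section{Introduction}\label{sec: intro}

\subsection{Lagrangians in a fixed Weinstein domain}

A basic question in symplectic topology asks which closed manifolds occur as Lagrangians in a given symplectic manifold. We study this question for exact Lagrangians in Weinstein domains, which are compact by definition. In the best understood examples the answer is very restrictive. A closed exact Lagrangian in a cotangent bundle is simple homotopy equivalent to the zero-section \cite{AK}. Even without exactness, a closed orientable prime Lagrangian in $\C^3$ is the product of a circle and a surface \cite{Fukaya, Irie}, and a uniruled projective threefold contains no hyperbolic Lagrangian \cite{EGH}.

There is much more freedom if the ambient domain may depend on the Lagrangian. Eliashberg, Ganatra, and Lazarev \cite{EGL} embedded any closed $n$-manifold, $n \ge 3$, that meets the formal requirements into some Weinstein structure on $T^*S^n$. Lazarev \cite{Lazarev} proved that finitely many almost symplectomorphic Weinstein domains of dimension at least six always lie in a common one. He deduced that any finite list of such manifolds fits into one exotic cotangent bundle. For an infinite list, his construction uses infinitely many handles and the result is no longer compact. He left open whether one Weinstein domain can contain all the others in its formal class, and even whether one domain can contain closed exact Lagrangians of infinitely many homotopy types \cite[Section 1.1]{Lazarev}.

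Several other constructions produce many Lagrangians. Each of the infinite families in \cite{Vianna, STW, CG} has a single diffeomorphism type. Mak and Ruddat \cite{MR} found many Lagrangian graph manifolds in mirror quintic threefolds, and Gayet \cite{Gayet} found prescribed Lagrangians in projective hypersurfaces whose degree depends on the Lagrangian. Ekholm, Eliashberg, Murphy, and Smith \cite{EEMS} embedded $M \# (S^1 \times S^2)$ in $\C^3$ for every closed orientable three-manifold $M$. Their embeddings are not exact, and by the result on prime Lagrangians above the extra summand cannot be dropped.

Our main result is that finitely many handles are enough for all orientable three-manifolds at once.

\begin{theorem}\label{thm: main}
There is a Weinstein domain $U^6$ such that every closed connected orientable three-manifold embeds in $U^6$ as an exact Lagrangian.
\end{theorem}

See Section \ref{ssec: three_manifolds} for the proof. Equivalently, sufficiently small disk cotangent bundles of all these manifolds have exact symplectic embeddings into $U$. So this infinite family of Weinstein domains has a compact upper bound with respect to exact embeddings.

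\begin{example}
The domain $U$ contains every lens space, hyperbolic homology spheres of arbitrarily large volume, and connected sums with arbitrarily many summands. Hence in general a Weinstein domain imposes no bound on the homology, Heegaard genus, or simplicial volume of its exact Lagrangians. Moreover, the negative Liouville flow moves each of these Lagrangians into any prescribed neighborhood of the three-dimensional skeleton of $U$.
\end{example}

Theorem \ref{thm: main} has a consequence for closed symplectic manifolds.

\begin{corollary}\label{cor: projective}
There is a smooth complex projective threefold with a K\"ahler form that contains every closed connected orientable three-manifold as a Lagrangian submanifold.
\end{corollary}
\begin{proof}
After a Weinstein homotopy, $U$ is a Stein domain \cite{CE}, and it still contains all of these Lagrangians by Section \ref{ssec: liouville}. Lisca and Mati\'c \cite{LM} proved that every Stein domain embeds symplectically in a smooth projective variety of the same dimension, equipped with a K\"ahler form.
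\end{proof}

There is also a version for Lagrangians with boundary. Legendrians with arbitrarily large finite numbers of topologically distinct exact fillings were constructed in \cite{CGHS} and \cite{Lazarev}, and the case of infinitely many fillings is raised in \cite[Section 5.2]{Lazarev}. We find a Legendrian two-sphere for which every orientable topological type occurs.

\begin{corollary}\label{cor: fillings}
There are a Weinstein domain $U_0^6$ and a Legendrian sphere $\Lambda^2 \subset \partial U_0$ such that every compact connected orientable three-manifold with boundary $S^2$ is diffeomorphic to an exact Lagrangian filling of $\Lambda$.
\end{corollary}

See Section \ref{ssec: three_manifolds}. In higher dimensions we can prescribe the fundamental group. The next statement is a symplectic counterpart of Higman's theorem that one finitely presented group contains all the others \cite{Higman}.

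\begin{theorem}\label{thm: groups}
For each $n \ge 5$, there is a Weinstein domain $U^{2n}$ such that every finitely presented group is the fundamental group of a closed exact Lagrangian in $U^{2n}$.
\end{theorem}

See Section \ref{ssec: groups}. These results do not settle Lazarev's question about maximal Weinstein domains in general. We bound the cotangent bundles of three-manifolds rather than all domains in a formal class, and we do not prescribe the smooth topology of $U$. We also do not prove that our Lagrangians are regular in the sense of \cite{EGL}, that is, that their complements are Weinstein cobordisms.

\subsection{Storing and transporting surfaces}

We embed a three-manifold by means of a Heegaard splitting. This requires a fixed four-dimensional domain that contains Lagrangian surfaces of unbounded genus, together with a finite amount of data that accounts for their gluing maps. Both come from the following result.

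\begin{theorem}\label{thm: selfcobordism_intro}
There is a Legendrian link in the unit cotangent bundle of $T^2$ that has an exact Lagrangian filling and a connected orientable exact Lagrangian cobordism of genus three to itself.
\end{theorem}

See Theorem \ref{thm: selfcobordism} for the precise statement. By repeating this cobordism, we can store any amount of genus inside $T^*T^2$ without changing the Legendrian boundary. We join two such copies of $T^*T^2$ to get a Weinstein domain $F^4$ containing closed Lagrangian surfaces. Between the two copies, a bounded part of the surface is exposed. Any diffeomorphism of the exposed part extends to a symplectic embedding of a subdomain of $F$, and this subdomain does not depend on how much genus is stored. One such embedding shifts genus from one copy of $T^*T^2$ to the other, and finitely many others perform Dehn twists. Together they generate the mapping class groups of subsurfaces of arbitrarily large genus.

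We then use these embeddings as the monodromies of a partially defined $F$-bundle over a fixed surface. Transporting a Lagrangian surface along an embedded arc in the base gives an embedded Lagrangian cylinder. If the base has an extra handle, every word in the monodromies is spelled by some embedded arc, up to cancellation. Finally we close up both ends with Lagrangian handlebodies. No holomorphic curves or h-principles are needed for Theorem \ref{thm: main}.

Several of these steps have precedents. The use of shifts and finitely many twists to generate mapping class groups of all genera follows the asymptotic mapping class groups of Funar and Kapoudjian \cite{FK} and the surface Houghton groups of \cite{ABKL}. Bundles over a base of positive genus were used to construct infinite families of symplectic fillings in \cite{BV, Zhou}. The cobordism in Theorem \ref{thm: selfcobordism_intro} was suggested by the conjugate Lagrangians of Shende, Treumann, Williams, and Zaslow \cite{STWZ}, and our Lagrangian handlebodies fill a version of Ekholm's Legendrian double \cite{Ekholm}.

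\medskip

The paper is organized as follows. Section \ref{sec: background} collects standard facts on exact Lagrangians and on gluing Liouville domains. In Section \ref{sec: storing}, we prove Theorem \ref{thm: selfcobordism_intro} and construct $F$. In Section \ref{sec: transporting}, we realize mapping classes by Lagrangian cylinders in a fixed domain. The remaining results are proven in Section \ref{sec: universal}.

\section{Background}\label{sec: background}

\subsection{Liouville domains and exact Lagrangians}\label{ssec: liouville}

We use the terminology of \cite{CE}. For a Liouville domain $(X, \lambda)$, we write $Z$ for the Liouville field, defined by $i_Z d\lambda = \lambda$, and $\widehat X$ for the completion. If a domain has corners and $Z$ points outward along every face, we round the corners without comment. A codimension zero embedding $\iota: N \to \widehat X$ of a Liouville domain is \textit{exact} if $\iota^*\lambda - \lambda_N$ is exact.

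Liouville homotopic domains have exact symplectomorphic completions, and the symplectomorphism can be chosen to preserve the Liouville forms outside a compact set \cite[Proposition 11.8]{CE}. Also, the negative Liouville flow moves any closed exact Lagrangian of $\widehat X$ into $X$. So the set of closed manifolds that embed in $X$ as exact Lagrangians depends only on the Liouville homotopy class of $X$. \textit{We may therefore use a different Liouville form in this class for each Lagrangian.} We say that $X$ is \textit{Weinstein up to homotopy} if it is Liouville homotopic to a Weinstein domain.

Let $S$ be a closed manifold. An \textit{exact isotopy} is a path $e_t: S \to \widehat X$, $t \in [0,1]$, of exact Lagrangian embeddings, which we take to be constant near $t = 0, 1$. Given one, there are functions $h_t: S \to \R$, equal to zero for $t$ near $0$ and $1$, such that the \textit{suspension}
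\begin{equation}\label{eqn: suspension}
S \times [0,1] \to \widehat X \times T^*[0,1], \qquad (q,t) \mapsto (e_t(q), t, h_t(q))
\end{equation}
is a Lagrangian embedding.

A compact Lagrangian $L$ with boundary is \textit{strongly exact} if $\lambda|_L = dh$ for a function $h$ that vanishes near all of $\partial L$. Then $Z$ is tangent to $L$ near $\partial L$. A Lagrangian cobordism in a symplectization is strongly exact if it has a primitive that vanishes on both cylindrical ends. Concatenations of strongly exact pieces are exact. Moving one piece by the Liouville flow, and adjusting the lengths of the adjacent cylinders, is an exact isotopy.

\subsection{Lagrangian caps}

Let $(Y, \lambda)$ be an exact symplectic manifold without boundary, and let $X \subset Y$ be a codimension zero submanifold such that $(X, \lambda)$ is a Weinstein domain, possibly disconnected. A \textit{Lagrangian cap} for $X$ is a strongly exact Lagrangian $C \subset Y \setminus \Int X$ with $C \cap \partial X = \partial C$. The next lemma is the standard description of $T^*C$ as a generalized Weinstein handle; compare \cite{EGL}.

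\begin{lemma}\label{lem: caps}
Let $C$ be a Lagrangian cap for $X$, with primitive $h$.
\begin{enumerate}
\item There is a function $g$ near $X \cup C$, with $g = 0$ near $X$ and $g|_C = -h$, such that $X \cup C$ has arbitrarily small neighborhoods $N$ for which $(N, \lambda + dg)$ is a Weinstein domain.
\item Let $C'$ be another Lagrangian cap for $X$, and let $\phi: C \to C'$ be a diffeomorphism that is the identity near $\partial C$. Then $\mathrm{id}_X \cup \phi$ extends to an exact symplectomorphism between neighborhoods of $X \cup C$ and $X \cup C'$.
\end{enumerate}
\end{lemma}
\begin{proof}
For a vector field $w$ on a manifold, let $\lambda_w = \lambda_{can} - d\langle p, w\rangle$ on its cotangent bundle. The Liouville field of $\lambda_w$ is the sum of the fiberwise radial field and the cotangent lift of $w$.

The Legendrian neighborhood theorem and the Liouville flow identify a neighborhood of $\partial C$ in $Y$ with a neighborhood of the zero-section in $T^*(\partial C \times (-\epsilon, \epsilon))$. If $s$ is the coordinate on $(-\epsilon, \epsilon)$, then $\lambda = \lambda_{\partial_s}$, the domain $X$ is $\{s \le 0\}$, and $C$ is the part of the zero-section over $\{s \ge 0\}$. By the relative Lagrangian neighborhood theorem, this extends to a symplectic identification of a neighborhood of $C$ with a neighborhood of the zero-section in $T^*C$.

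For (1), extend $s$ to a Morse function on $C$, and extend $\partial_s$ to a gradient field $w$ of this function whose derivative has norm less than $1$ at its zeros. The form $\lambda_w - \lambda$ is closed, vanishes near $\partial C$, and restricts to $-dh$ on $C$. So it equals $dg$ for a function $g$ as in the statement. Near $C$, the zeros of the Liouville field of $\lambda_w$ are those of $w$, and the field expands the cotangent fibers there. Hence their stable manifolds lie in $X \cup C$ and cover $C$. We obtain $N$ by enlarging $X$ slightly and attaching thin Weinstein handles along these stable manifolds.

For (2), use the same coordinates near $\partial C = \partial C'$ for both caps. The identity near $X$ and the cotangent lift of $\phi$ fit together to give a symplectomorphism $\Phi$. If $h'$ is the primitive on $C'$, then the closed form $\Phi^*\lambda - \lambda$ vanishes near $X$ and restricts to $d(h' \circ \phi - h)$ on $C$. The function $h' \circ \phi - h$ vanishes near $\partial C$, so the form is exact on a neighborhood that deformation retracts to $X \cup C$.
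\end{proof}

\subsection{Gluing along hypersurfaces}\label{ssec: gluing}

Let $(W, \lambda)$ be a Liouville domain, possibly disconnected. A compact hypersurface $F \subset \partial W$ is a \textit{Liouville} or \textit{Weinstein hypersurface} if $(F, \lambda|_F)$ is a Liouville or Weinstein domain. The Reeb flow identifies a thickening of $F$ with $(F \times [-\epsilon, \epsilon], \lambda|_F + dz)$.

Suppose that $F_0, F_1 \subset \partial W$ are disjoint Liouville hypersurfaces, both identified with $(F, \lambda_F)$. Let $b$ be a two-dimensional Weinstein $1$-handle, which we call a \textit{band}. We can attach $F \times b$, with the sum of the two Liouville forms, to the thickenings of $F_0$ and $F_1$. This operation is due to Avdek \cite{Avdek}; see also \cite[Section 3.1]{Eliashberg}. The result is a Liouville domain, and a homotopy of the data $(W, F_0, F_1)$ induces a Liouville homotopy of the result. If $F$ is Weinstein, the operation attaches a Weinstein cobordism to $W$, with one handle of index $k+1$ for each $k$-handle of $F$. In that case, the result is Weinstein up to homotopy if $W$ is.

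Lagrangians can be glued at the same time. Let $S \subset F$ be a closed Lagrangian with $\lambda_F|_S = 0$. Suppose that a Lagrangian $V \subset W$ has the copies of $S$ in $F_0$ and $F_1$ as boundary components, meets $F_0 \cup F_1$ nowhere else, and satisfies $\lambda|_V = 0$ near these components. Then the union of $V$ with the product of $S$ and the core of $b$ is a smooth Lagrangian, since both pieces are tangent to the Liouville field where they meet.

\section{Storing Lagrangian surfaces}\label{sec: storing}

\subsection{A self-cobordism of positive genus}

The following is the precise form of Theorem \ref{thm: selfcobordism_intro}.

\begin{theorem}\label{thm: selfcobordism}
There are a Weinstein domain $A$ with completion $T^*T^2$ and an oriented two-component Legendrian link $\ell \subset \partial A$ with the following properties.
\begin{enumerate}
\item The link $\ell$ is the oriented boundary of a strongly exact Lagrangian annulus $L_0 \subset A$.
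\item In the symplectization of $\partial A$, there is a strongly exact oriented Lagrangian cobordism $K$ from $\ell$ to $\ell$ that is connected and has genus three.
\end{enumerate}
\end{theorem}
\begin{proof}
Use coordinates $u \in \R/2\pi\Z$ and $y \in \R/\Z$ on $T^2$, with $\lambda_{can} = \xi\, du + \eta\, dy$. Fix a large constant $k$. Choose $v: \R/\Z \to \R$ such that $v' < 1$ everywhere and $v = \pm 1/k$ near $y = \pm 1/4$. We set
$$
\lambda = \lambda_{can} - d(v(y)\eta), \qquad \rho = \sqrt{\xi^2 + k^{-2}\eta^2}.
$$
The Liouville field of $\lambda$ is $Z = \xi\partial_\xi + (1 - v')\eta\partial_\eta + v\partial_y$, so $d\rho(Z) > 0$ away from the zero-section. Hence $A = \{\rho \le e^{k/4}\}$ is a Liouville domain with completion $(T^*T^2, \lambda)$.

\smallskip
\textit{An immersed cylinder.} Let $a: \R \to (0, \infty)$ be a smooth even function with $a'' > 0$ and $a(t) = e^{k|t|}$ for $|t| \ge 1/8$. Define
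$$
j: \R/2\pi\Z \times \R \to T^*T^2, \qquad j(u,t) = \big(u,\ t \bmod 1,\ a(t)\cos u,\ a'(t) \sin u\big).
$$
Locally this is the graph of $d(a(t) \sin u)$, so $j$ is a Lagrangian immersion and
$$
j^*\lambda = dh, \qquad h(u,t) = \big(a(t) - v(t)a'(t)\big)\sin u.
$$
By the choice of $v$, the function $h$ vanishes near $|t| = 1/4$ and near $|t| = 5/4$. We have $\rho \circ j = e^{k|t|}$ for $|t| \ge 1/8$, and $\rho \circ j \le e^{k/8}$ for $|t| \le 1/8$.

Suppose that $j(u,t) = j(u,t')$ with $t \ne t'$. Then $t - t' \in \Z$. Since $a'$ is injective, $\sin u = 0$. It follows that $a(t) = a(t')$, and so $t' = -t$. Thus the double points of $j$ are
$$
j(u,t) = j(u,-t), \qquad u \in \{0, \pi\}, \quad t \in \{1/2, 1, 3/2, \dots\},
$$
and $h = 0$ at both preimages of each one. Orient the cylinder by $du \wedge dt$. At a double point, the two oriented tangent planes have bases
$$
(\partial_u + c\,\partial_\eta,\ \partial_y + c\,\partial_\xi) \quad \text{and} \quad (\partial_u - c\,\partial_\eta,\ \partial_y - c\,\partial_\xi),
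$$
where $c = a'(t)\cos u \ne 0$. These four vectors define the same orientation as $(\partial_u, \partial_y, \partial_\eta, \partial_\xi)$, which is the symplectic orientation. So each double point is transverse and positive.

Let $L_0 = j(\{|t| \le 1/4\})$ and $\ell = \partial L_0$. Then $L_0$ is embedded and satisfies (1). Let $K' = j(\{1/4 \le |t| \le 5/4\})$. It lies in the shell $\{e^{k/4} \le \rho \le e^{5k/4}\}$ and consists of two embedded annuli that meet in four points.

\smallskip
\textit{Surgery.} We remove these four points by Lagrangian surgery \cite{Polterovich}. Choose a Darboux ball in which the two branches are $\R^2$ and $i\R^2 \subset \C^2$. We replace them by the neck
$$
\{\gamma(s)x : s \in \R,\ x \in S^1 \subset \R^2\},
$$
where $\gamma$ is an embedded curve in $\C \setminus \{0\}$ that comes in along the positive real axis and leaves along the positive imaginary axis. We keep $\gamma$ in the sector $-\pi/4 \le \arg z \le \pi/2$, so the neck is embedded. By letting $\gamma$ dip below the real axis before it turns, we also arrange that $\int_\gamma r^2 d\theta = 0$. Then the radial Liouville form of $\C^2$ has a primitive on the neck that vanishes at both ends. This form differs from $\lambda$ by an exact form on the ball, and $h$ has equal values on the two branches at the double point. Hence $h$ extends over the neck as a primitive of $\lambda$.

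An orientation of the neck induces the standard orientation on one of $\R^2, i\R^2$ and the opposite orientation on the other. With these orientations the two planes intersect positively. So our surgeries respect orientations. The result is an embedded, strongly exact, connected, oriented surface with four boundary circles and Euler characteristic $-8$. Its genus is three.

\smallskip
\textit{The ends.} Extend this surface along the trajectories of $Z$ to a cobordism from $\ell$ to some link $\ell' \subset \partial A$. Multiplication of covectors by $e^r$ rescales $\lambda$ and $\rho$ by $e^r$. For $r = k$, it takes $j(u, \pm 1/4)$ to $j(u, \pm 5/4)$. Projecting the images of $\ell$ for $0 \le r \le k$ to $\partial A$ along $Z$, we get a Legendrian isotopy of oriented links from $\ell$ to $\ell'$.

As in \cite{Chantraine}, extend the reverse isotopy to a contact isotopy and lift it to the symplectization. Cut off the resulting homogeneous Hamiltonian so that it vanishes on and below the shell. The time-one map takes our cobordism to a cobordism $K$ from $\ell$ to $\ell$. The primitive is unchanged along trajectories on which the Hamiltonian is homogeneous, so $K$ is strongly exact.

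Finally, scaling $v$ to zero shows that $A$ is Weinstein up to homotopy. By Section \ref{ssec: liouville}, we may identify $\widehat A$ with a Weinstein manifold so that the Liouville forms differ by the differential of a function that is locally constant outside a compact set. Since $\partial A$ is connected, we can take this function to have compact support. We replace $A$ by a large Weinstein domain in this manifold, and extend $L_0$ by a cylinder.
\end{proof}

\begin{remark}
For a null-homologous link, an oriented Lagrangian cobordism $K$ raises the Thurston--Bennequin invariant by $-\chi(K)$ \cite{Chantraine}, so no such self-cobordism exists. Our link represents twice the fiber class of the unit cotangent bundle.
\end{remark}

For $m \ge 0$, concatenate $L_0$ with $m$ copies $K_1, \dots, K_m$ of $K$, and move the non-cylindrical part into $A$ by the Liouville flow. This gives a strongly exact filling
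$$
L_m = L_0 \cup K_1 \cup \dots \cup K_m \subset A
$$
of $\ell$. It is connected and oriented, and has genus $4m$.

\subsection{Heegaard surfaces and handlebodies}\label{ssec: handlebodies}

Let $s \ge 0$ be the coordinate on the cylindrical end of $\widehat A$. Let $\zeta: \widehat A \to [0, \infty)$ be a smooth proper function that vanishes on $A$ and is a function of $s$ with positive derivative for $s > 0$. We set
$$
B = \{(q, z) \in \widehat A \times \C : \zeta(q) + |z|^2 \le 1\},
$$
with the sum $\lambda_B$ of $\lambda_A$ and the radial Liouville form on $\C$. This is $A \times D^2$ with rounded corners, so it is Weinstein up to homotopy. Its boundary contains the two hypersurfaces $A_\pm = A \times \{\pm 1\}$ and the Legendrian
$$
P = \partial B \cap \big((\ell \times [0, \infty)) \times \R\big) \cong \ell \times [-1, 1],
$$
which joins the copies of $\ell$ in $\partial A_-$ and $\partial A_+$. Let $X = A_- \sqcup A_+$.

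\begin{lemma}\label{lem: F}
There is a Weinstein hypersurface $F \subset \partial B$ that contains $X \cup P$ in its interior and meets $\Int A \times \C$ exactly in $\Int X$.
\end{lemma}
\begin{proof}
The Reeb field is transverse to $\{\operatorname{Im} z = 0\}$ near $X$, and it is nowhere tangent to $P$. Using a partition of unity, choose a function near $X \cup P$ in $\partial B$ that equals $\pm \operatorname{Im} z$ near $A_\pm$, vanishes on $P$, and has positive derivative along the Reeb field. Its zero set $Y$ is an exact symplectic manifold in which $P$ is a Lagrangian cap for $X$, with primitive zero. Lemma \ref{lem: caps}(1) gives a function $g$, vanishing near $X$ and on $P$, and small Weinstein neighborhoods $(N, \lambda_B|_Y + dg)$. Move each point $x \in N$ by the Reeb flow for time $g(x)$. This map pulls $\lambda_B$ back to $\lambda_B|_Y + dg$. If $N$ is small, it is an embedding and its image $F$ has the stated properties.
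\end{proof}

We write $\lambda_F = \lambda_B|_F$. For $a, b \ge 0$, placing $L_a$ in $A_-$ and $L_b$ in $A_+$ gives a closed connected exact Lagrangian surface
$$
S_{a,b} = L_a \cup P \cup L_b \subset \Int F.
$$
We call $L_a$ its \textit{left half}. When $a = b$, this surface bounds a Lagrangian handlebody in $B$.

\begin{proposition}\label{prop: handlebody}
For each $m$, there is a function $f_m$ on $B$, whose restriction to $F$ has compact support in $\Int X$, with the following properties.
\begin{enumerate}
\item For all $t \in [0,1]$, the form $\lambda_B + t\, df_m$ makes $B$ a Liouville domain and $F$ a Liouville hypersurface.
\item The form $\lambda_B + df_m$ vanishes on a Lagrangian $H_m \subset B$ with boundary $S_{m,m}$. The manifold $H_m$ is $L_m \times [-1,1]$ with rounded corners, and the two halves of $S_{m,m}$ are $L_m \times \{\pm 1\}$.
\end{enumerate}
\end{proposition}
\begin{proof}
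Since $L_m$ is strongly exact, there is a function $f_m$ with compact support in $\Int A$ such that $\lambda_A + df_m$ vanishes on $L_m$. Pull it back to $B$. Over $\Int A$, the boundary of $B$ is $\{|z| = 1\}$, and adding $t\,df_m$ does not change the $\C$-component of the Liouville field. Together with Lemma \ref{lem: F}, this gives (1). For (2), let $H_m = B \cap (\widehat L_m \times \R)$, where $\widehat L_m = L_m \cup (\ell \times [0, \infty))$.
\end{proof}

\subsection{Moves}\label{ssec: moves}

We will act on the surfaces $S_{a,b}$ by symplectic maps that are defined only on subdomains of $\widehat F$.

\begin{definition}
A \textit{move} on a Weinstein domain $F$ is a Weinstein domain $N$ together with two exact embeddings $\iota^-, \iota^+: N \to \widehat F$. Its inverse is obtained by exchanging $\iota^-$ and $\iota^+$. Let $e_0, e_1: S \to \widehat F$ be exact Lagrangian embeddings of a closed manifold. The move \textit{takes $e_0$ to $e_1$} if there is an exact Lagrangian embedding $e: S \to \Int N$ such that $\iota^- \circ e$ is exact isotopic to $e_0$ and $\iota^+ \circ e$ is exact isotopic to $e_1$. A word $\mu_1 \cdots \mu_r$ in moves and their inverses takes $e_0$ to $e_r$ if there are $e_1, \dots, e_{r-1}$ such that $\mu_i$ takes $e_{i-1}$ to $e_i$ for all $i$.
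\end{definition}

Note that words are applied from left to right, and that all embeddings and isotopies are parametrized.

We return to the domain $F$ of Lemma \ref{lem: F}. Under the Liouville flow, $A_-$ and $A_+$ sweep out two disjoint copies of $\widehat A$ in $\widehat F$. Since $\lambda_F$ vanishes on $P$, the Liouville field is tangent to $P$, and $P$ meets each copy of $\widehat A$ exactly in the cylinder $\ell \times [0, \infty)$. Insert $i$ copies of $K$ into the cylinder leaving $A_-$, and $j$ copies into the cylinder leaving $A_+$. This turns $P$ into another Lagrangian cap $C_{i,j} \subset \widehat F$ for $X$.

If $a \ge i$ and $b \ge j$, there is a natural diffeomorphism
\begin{equation}\label{eqn: expose}
S_{a,b} \cong L_{a-i} \cup C_{i,j} \cup L_{b-j} \subset \widehat F.
\end{equation}
As an embedding, it is exact isotopic to the inclusion of $S_{a,b}$. Indeed, the two differ by sliding strongly exact pieces along the Liouville flow in the two copies of $\widehat A$. We use \eqref{eqn: expose} to regard $C_{i,j}$ as a subsurface of $S_{a,b}$.

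Let $\phi: C_{i,j} \to C_{i',j'}$ be a diffeomorphism that is the identity near the boundary. Extending it by the identity on $L_{a-i}$ and $L_{b-j}$, we get diffeomorphisms
$$
\phi: S_{a,b} \to S_{a-i+i',\, b-j+j'}
$$
for all $a \ge i$ and $b \ge j$. The point of the next statement is that a single move implements all of them.

\begin{proposition}\label{prop: moves}
\leavevmode
\begin{enumerate}
\item For each $\phi$ as above, there is a move on $F$ that takes $e$ to $\phi \circ e$, for all $a \ge i$, all $b \ge j$, and all diffeomorphisms $e: S \to S_{a,b}$.
\item For each diffeomorphism $\beta$ of $L_1$ that is the identity near the boundary, there is a move on $F$ that takes $e$ to $\beta \circ e$, for all $b$ and all diffeomorphisms $e: S \to S_{1,b}$. Here $\beta$ acts on the left half.
\end{enumerate}
\end{proposition}
\begin{proof}
For (1), Lemma \ref{lem: caps}(2) extends $\mathrm{id}_X \cup \phi$ to an exact symplectomorphism $\Phi$ defined near $X \cup C_{i,j}$. Let $N$ be a Weinstein neighborhood from Lemma \ref{lem: caps}(1) that lies in the domain of $\Phi$. Let $\iota^-$ be the inclusion of $N$, and let $\iota^+ = \Phi|_N$. The surface $L_{a-i} \cup C_{i,j} \cup L_{b-j}$ lies in $X \cup C_{i,j} \subset \Int N$ for all $a$ and $b$, and $\Phi$ maps it by $\phi$ to $L_{a-i} \cup C_{i',j'} \cup L_{b-j}$. The claim now follows from the isotopies in \eqref{eqn: expose}. For (2), apply the same argument to $L_1 \cup P$, which is a Lagrangian cap for $A_+$.
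\end{proof}

\section{Transporting Lagrangian surfaces}\label{sec: transporting}

\subsection{Partial bundles over a surface}

In this subsection and the next, $F$ can be any Weinstein domain.

A \textit{labelled surface} is an oriented surface $\Sigma$ obtained by attaching bands to a compact connected surface $D$ with boundary, together with a direction and a move on $F$ for each band, and two points $p_0, p_1 \in \partial D$ away from the bands. By an \textit{arc} in $\Sigma$, we mean a properly embedded arc from $p_0$ to $p_1$ that meets each band in strands parallel to its core. An arc \textit{spells} a word: each time it crosses a band, we record the move of that band or its inverse, according to the direction of the crossing.

\begin{definition}\label{def: realize}
Let $W$ be a Liouville domain with two disjoint hypersurfaces $F_0, F_1 \subset \partial W$ identified with $(F, \lambda_F)$. Let $S \subset \Int F$ be a closed exact Lagrangian, and let $\phi$ be a diffeomorphism of $S$. We say that $W$ \textit{realizes} $\phi$ if, for every $f \in C_c^\infty(\Int F)$ with $(\lambda_F + df)|_S = 0$, there is a homotopy of $(W, F_0, F_1)$ with the following properties.
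\begin{enumerate}
\item During the homotopy, both hypersurfaces carry the form $\lambda_F + t\,df$, where $t$ goes from $0$ to $1$.
\item At the end, there is a proper Lagrangian embedding $S \times [0,1] \to W$ whose ends are the inclusion $S \to F_0$ and the map $\phi: S \to F_1$. The Liouville form vanishes on it near both ends.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm: bundle}
For each labelled surface $\Sigma$, there is a triple $(W, F_0, F_1)$, with $W$ Weinstein up to homotopy, that has the following property. Let $S \subset \Int F$ be a closed exact Lagrangian and $\phi$ a diffeomorphism of $S$. If some arc in $\Sigma$ spells a word that takes the inclusion of $S$ to $\phi$, then $W$ realizes $\phi$.
\end{theorem}
\begin{proof}
Choose a Weinstein form $\lambda_\Sigma$ on $\Sigma$ for which $D$ is a subdomain and the bands are $1$-handles. Let $F^+ \subset \widehat F$ be the image of $F$ under the Liouville flow for a time so large that its interior contains $F$ and the images of the embeddings in all of the labels.

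Start with $F^+ \times D$. For each band $b$, with move $(N, \iota^-, \iota^+)$, attach $N \times b$ using $\iota^-$ over the initial attaching interval of $b$ and $\iota^+$ over the final one. Call the result $W$.

For each attaching interval $\alpha$, with embedding $\iota_\alpha$, choose $f_\alpha \in C_c^\infty(\Int F^+)$ such that $\iota_\alpha^*(\lambda_F + df_\alpha) = \lambda_N$. Choose cutoff functions $\chi_\alpha$ on $D$ that equal $1$ near $\alpha$, with supports disjoint from each other and from $p_0, p_1$. For $\kappa > 0$, the forms
$$
\lambda_F + \kappa\lambda_\Sigma + \sum_\alpha d(\chi_\alpha f_\alpha) \ \text{ on } F^+ \times D, \qquad \lambda_N + \kappa\lambda_\Sigma \ \text{ on } N \times b
$$
fit together smoothly. Their differential is a split symplectic form on each piece. On $N \times b$ the Liouville field is $Z_N + Z_\Sigma$, and on $F^+ \times D$ it is
\begin{equation}\label{eqn: field}
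Z_F + Z_\Sigma + \sum_\alpha \big(\chi_\alpha Y_{f_\alpha} + \kappa^{-1} f_\alpha Y_{\chi_\alpha}\big).
\end{equation}
Here $Y_{f_\alpha}$ and $Y_{\chi_\alpha}$ are dual to $df_\alpha$ and $d\chi_\alpha$ with respect to $d\lambda_F$ and $d\lambda_\Sigma$. The field \eqref{eqn: field} points outward along $\partial F^+ \times D$, because the $f_\alpha$ vanish there. For large $\kappa$, it also points out of $F^+ \times D$ along all of $F^+ \times \partial D$. So the Liouville field points outward along every face of $W$, including the faces $(F^+ \setminus \iota_\alpha(N)) \times \alpha$.

Scaling the $f_\alpha$ to zero shows that $F^+ \times D$ is Weinstein up to homotopy. The domain $W$ is obtained from it by gluing along Weinstein hypersurfaces as in Section \ref{ssec: gluing}, so $W$ is also Weinstein up to homotopy. We set $F_i = F \times \{p_i\}$. Enlarging $F^+$ or increasing $\kappa$ gives a homotopy of $(W, F_0, F_1)$ that does not change the forms on $F_0$ and $F_1$.

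Now let $\gamma$ be an arc as in the statement, and let $f$ be as in Definition \ref{def: realize}. We may assume that $\gamma$ is tangent to $Z_\Sigma$ near its ends. We construct an embedding of $S \times \gamma$ into $W$ one strand at a time.

For each strand of $\gamma$ in a band, the hypothesis provides an embedding $e: S \to \Int N$. Over this strand we use the product of $e$ with the inclusion of the strand. For each strand in $D$, embeddings $S \to \widehat F$ are now prescribed at both ends; at $p_0$ and $p_1$ these are the inclusion and $\phi$. By hypothesis, the two embeddings are exact isotopic. Enlarge $F^+$ so that its interior contains these finitely many isotopies.

Around a short segment in the interior of each strand in $D$, choose a rectangle that is disjoint from the rest of $\gamma$ and from the other rectangles. For some $\delta > 0$, we can identify each rectangle, equipped with the form $\kappa\, d\lambda_\Sigma$, with $[0,1] \times (-\kappa\delta, \kappa\delta) \subset T^*[0,1]$ so that the segment is the zero-section. If $\kappa$ is large enough, the suspension \eqref{eqn: suspension} of the corresponding isotopy fits over the rectangle. Over the rest of the strand we use products. Each of these pieces is an embedded Lagrangian, and pieces that are not adjacent have disjoint projections to $\Sigma$. So together they form a Lagrangian embedding of $S \times [0,1]$ with the required ends.

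Finally, let $\chi$ be a cutoff function on $D$ that equals $1$ near $p_0, p_1$ and has support disjoint from those of the $\chi_\alpha$. After increasing $\kappa$ once more, adding $t\,d(\chi f)$ for $t \in [0,1]$ is a Liouville homotopy, by the computation \eqref{eqn: field}. It does not change the symplectic form. At $t = 1$, the Liouville form near $F_0$ and $F_1$ is $\lambda_F + df + \kappa\lambda_\Sigma$, which vanishes on $S \times \gamma$ there.
\end{proof}

\subsection{Words spelled by embedded arcs}

The arc in Theorem \ref{thm: bundle} has to be embedded. The next lemma shows that embedded arcs still spell enough words.

\begin{lemma}\label{lem: words}
Let $\mu_1, \dots, \mu_l$ and $x_1, \dots, x_k$ be moves. There is a labelled surface $\Sigma$ with the following property. For every element $w$ of the free group on $x_1, \dots, x_k$, there is a word $\widetilde w$ that freely reduces to $w$, such that for all $n_1, \dots, n_l \ge 0$ some arc in $\Sigma$ spells exactly
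$$
\mu_1^{n_1} \cdots \mu_l^{n_l}\, \widetilde w.
$$
\end{lemma}
\begin{proof}
Two labelled surfaces can be joined by boundary connected sum at the point $p_1$ of the first and the point $p_0$ of the second. Arcs and their words then concatenate. So it is enough to treat each factor separately.

For $\mu_i$, take an annulus made from a disk and one band, with $p_0$ and $p_1$ on different boundary circles. A spiral with $n_i$ turns spells $\mu_i^{n_i}$.

For the last factor, let $\Sigma_0$ be a disk with $k$ bands labelled $x_1, \dots, x_k$, and identify $\pi_1(\Sigma_0)$ with the free group on the labels. Choose two small disks $\Delta, \Delta'$ in the interior of the disk. Remove their interiors and join their boundaries by a tube, which we regard as part of $D$. Let $\gamma_0$ be an arc that runs in $D$ from $p_0$ to $\partial \Delta$, through the tube, and from $\partial\Delta'$ to $p_1$.

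Choose an isotopy of $\Sigma_0$, fixed near $\partial \Sigma_0 \cup \Delta'$, that drags $\Delta$ around a loop representing $w$ and returns it pointwise to its initial position. The final map extends over the tube by the identity. Let $\gamma$ be the image of $\gamma_0$. In $\Sigma_0$, the part of $\gamma$ before the tube is homotopic to the corresponding part of $\gamma_0$ followed by the loop. The part after the tube is homotopic to the corresponding part of $\gamma_0$. After an isotopy, $\gamma$ meets the bands in parallel strands, and it spells a word $\widetilde w$ that reduces to $w$.
\end{proof}

The word $\widetilde w$ is typically much longer than $w$. Since moves are only partially defined, $\widetilde w$ need not apply to an embedding even if $w$ does. We deal with this by storing a large amount of extra genus. It will matter that $\widetilde w$ does not depend on the exponents $n_i$.

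\subsection{Realizing mapping classes}\label{ssec: mapping_classes}

From now on $F$ is the domain of Lemma \ref{lem: F}. We first fix some curves on $L_m$. Choose an orientation preserving two-sheeted covering $\ell \to S^1$. By the classification of surfaces, it extends to a double covering $L_0 \to D^2$ with two branch points, and to a double covering $K \to S^1 \times [0,1]$ with eight branch points. We place all the branch points on one radial line. Concatenating, we present $L_m$ as a double covering of a disk, branched over $8m+2$ points on a ray.

Let $c_i$ be the preimage of the segment between the $i$th and $(i+1)$st branch points, and let $\tau_i$ be the Dehn twist along $c_i$. The curves $c_1, \dots, c_{8m+1}$ form a chain, and $L_m$ is a regular neighborhood of their union. For $1 \le a \le m$, we call
$$
c_{8a-6}, \dots, c_{8a+1}
$$
the \textit{$a$th block}, and we set $\theta_a = \tau_{8a+1} \circ \dots \circ \tau_{8a-6}$. The first block and $c_1$ lie in $L_1$. For $a \ge 2$, the $a$th block lies in $K_{a-1} \cup K_a$, in a position that does not depend on $a$.

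For $1 \le d < m$, let $Q_d \subset K_{m-d} \cup \dots \cup K_m$ be a regular neighborhood of the last $d$ blocks. It has genus $4d$ and one boundary component. Together with its chain of curves, it is independent of $m$. By the theorem of Humphries \cite{Humphries}, in the form for one boundary component \cite{Wajnryb}, the mapping class group of $Q_d$ is generated by the twists along these $8d$ curves and along one more curve. For the extra curve we can take a boundary component of a regular neighborhood of the last three curves of the chain, so that it lies in $K_m$. We collect the twists along the remaining curves of the chain into
$$
\Theta = \theta_{m-d} \circ \dots \circ \theta_1 \circ \tau_1 = \tau_r \circ \dots \circ \tau_2 \circ \tau_1, \qquad r = 8(m-d)+1.
$$
Diffeomorphisms of $L_m$ will act on the left half of $S_{m,m}$, and by the identity elsewhere.

\begin{theorem}\label{thm: mapping_classes}
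There is a triple $(W^6, F_0, F_1)$, with $W$ Weinstein up to homotopy, that has the following property. Let $d \ge 1$, and let $\psi$ be a diffeomorphism of $Q_d$ that is the identity near the boundary. Then for all sufficiently large $m$, the domain $W$ realizes the diffeomorphisms $\psi$ and $\psi \circ \Theta$ of $S_{m,m}$.
\end{theorem}
\begin{proof}
We apply Proposition \ref{prop: moves} to the following twelve diffeomorphisms, and use the same names for the resulting moves.
\begin{itemize}
\item The \textit{shift} $\sigma: C_{1,0} \to C_{0,1}$ is any diffeomorphism that is the identity near the boundary. It exists because both surfaces are connected, have genus three, and have orientations that agree with a fixed orientation of $P$ near the boundary.
\item The maps $x_1, \dots, x_9$ are Dehn twists of $C_{2,0}$. The first eight are along the curves of the block that lies in its two copies of $K$. The ninth is along the extra Humphries curve of this block.
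\item The map $\nu: C_{1,1} \to C_{2,0}$ is $x_8 \circ \dots \circ x_1 \circ \sigma^{-1}$.
\item The map $\beta$ is the diffeomorphism $\theta_1 \circ \tau_1$ of $L_1$.
\end{itemize}
Let $\Sigma$ be the surface of Lemma \ref{lem: words} for $(\mu_1, \mu_2, \mu_3) = (\sigma, \beta, \nu)$ and the free generators $\sigma, x_1, \dots, x_9$. Let $W$ be the domain given by Theorem \ref{thm: bundle}. None of these choices depends on $d$, $\psi$, or $m$.

Fix $m$. A \textit{state of height $a$} is a diffeomorphism $S_{m,m} \to S_{a, 2m-a}$, considered up to isotopy. Using powers of $\sigma$, we identify all the surfaces $S_{a,2m-a}$ with $S_{m,m}$. A state is then a pair $(a, g)$, where $g$ is a mapping class of $S_{m,m}$. For $a \le m$, this identification restricts to the inclusion $L_a \subset L_m$ on left halves. So the moves act on states as follows:
\begin{align*}
\sigma&: (a, g) \mapsto (a-1, g), \\
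\beta&: (1, g) \mapsto (1, \theta_1 \circ \tau_1 \circ g), \\
\nu&: (a, g) \mapsto (a+1, \theta_{a+1} \circ g) \quad \text{for } 1 \le a < m.
\end{align*}
The moves $x_i$ preserve the height. At height $a$ with $2 \le a \le m$, they compose $g$ with the twists along the curves of the $a$th block and its extra curve.

Write $\psi$ as a product of Humphries generators and their inverses. Starting at height $m$, each of these is performed by a word $\sigma^j x_i^{\pm 1} \sigma^{-j}$ with $0 \le j < d$. Hence there is a word $w_\psi$, independent of $m$, that takes $(m, g)$ to $(m, \psi \circ g)$. Apply Lemma \ref{lem: words} to $w = \sigma^{-d} w_\psi$. It gives a word $\widetilde w$, of some length $q$, that is also independent of $m$. For $m \ge d + q + 2$, consider
\begin{equation}\label{eqn: word}
\sigma^{m-1}\, \beta\, \nu^{m-d-1}\, \widetilde w.
\end{equation}
The first three factors take the inclusion $(m, \mathrm{id})$ to $(m-d, \Theta)$. Each letter of $\widetilde w$ changes the height by at most one, and applies to every state of height between $2$ and $2m-2$. By the choice of $m$, all the letters of $\widetilde w$ can therefore be applied in turn. Deleting a pair of adjacent inverse letters does not change the final state. So the final state is the one given by $w$, which is $(m, \psi \circ \Theta)$.

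Thus the word \eqref{eqn: word} takes the inclusion of $S_{m,m}$ to $\psi \circ \Theta$. It is spelled by an arc in $\Sigma$, so $W$ realizes $\psi \circ \Theta$ by Theorem \ref{thm: bundle}. To realize $\psi$, use $w = w_\psi$ and take the first three exponents to be zero.
\end{proof}

\section{Universal Weinstein domains}\label{sec: universal}

\subsection{Lagrangian three-manifolds}\label{ssec: three_manifolds}

We now close up the cylinders of Theorem \ref{thm: mapping_classes} with the handlebodies of Proposition \ref{prop: handlebody}.

\begin{proof}[Proof of Theorem \ref{thm: main}]
Let
$$
U = B \cup_{F_0} W \cup_{F_1} B
$$
be obtained by gluing two copies of $(B, F)$ to the domain $W$ of Theorem \ref{thm: mapping_classes}, as in Section \ref{ssec: gluing}. Then $U$ is Weinstein up to homotopy. By Section \ref{ssec: liouville}, it suffices to embed each closed connected orientable three-manifold $M$ in some domain that is Liouville homotopic to $U$.

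The manifold $M$ has an open book decomposition with connected binding \cite{Myers}. Plumbing a Hopf band to an open book does not change the underlying manifold \cite{Stallings}, and by plumbing two of them we can raise the genus of the page by one and keep the binding connected. So $M$ is the open book $(Q_d, \psi)$ for some $d$ and $\psi$. Choose $m$ so large that $W$ realizes $\phi = \psi \circ \Theta$.

Deform both copies of $B$ as in Proposition \ref{prop: handlebody}, and deform $W$ as in Definition \ref{def: realize} with $f = f_m|_F$. We can do this so that the forms on the glued hypersurfaces agree at all times. This gives a Liouville homotopy of $U$. At its end, the two copies of $H_m$ and the cylinder in $W$ glue to a closed embedded Lagrangian
$$
M' = H_m \cup_\phi H_m.
$$
The Liouville form vanishes on the handlebody $H_m$, and $\pi_1(H_m) \to \pi_1(M')$ is onto. Hence $M'$ is exact.

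It remains to identify $M'$. It consists of two copies of $L_m \times [-1,1]$, glued by $\phi$ on one face and by the identity on the rest of the boundary. So it is the open book with page $L_m$ and monodromy
$$
\phi = \psi \circ \tau_r \circ \dots \circ \tau_1.
$$
A regular neighborhood of $c_i \cup \dots \cup c_{8m+1}$ is obtained from a regular neighborhood of $c_{i+1} \cup \dots \cup c_{8m+1}$ by attaching one band, over which $c_i$ runs once. Taking $i = r, r-1, \dots, 1$ in turn, we see that $(L_m, \phi)$ is obtained from $(Q_d, \psi)$ by plumbing $r$ Hopf bands. Therefore $M'$ is diffeomorphic to $M$.
\end{proof}

All of these Lagrangians pass exactly once over a certain critical handle of $U$. Removing this handle gives the statement about fillings.

\begin{proof}[Proof of Corollary \ref{cor: fillings}]
By the proof of Lemma \ref{lem: caps}, the handles of $F$ outside $X$ come from a Morse function on $P$. A local maximum of this function gives a $2$-handle whose core lies in $P$, and whose cocore meets $X \cup P$ only at the center of the handle. Consider the piece $F \times b$ that joins the first copy of $B$ to $W$. The product of our $2$-handle with $b$ is a Weinstein $3$-handle of $U$, which can be attached last. Let $U_0$ be the complement of this handle, and let $\Lambda \subset \partial U_0$ be its attaching sphere. Then $U_0$ is Weinstein up to homotopy.

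On $F \times b$, the homotopies used above change the Liouville form only over $\Int X$. So they are constant near the cocore of the $3$-handle, and they induce homotopies of the pair $(U_0, \Lambda)$. The Lagrangian $M'$ meets $F \times b$ in the product of $S_{m,m}$ and the core of $b$. Hence it meets the $3$-handle exactly in its core, and $M' \cap U_0$ is an exact filling of $\Lambda$ diffeomorphic to $M$ minus an open ball. A homotopy of pairs induces an exact symplectomorphism of completions, which is cylindrical at infinity and matches the Legendrians up to isotopy. So the original pair also has an exact filling of this diffeomorphism type.
\end{proof}

\subsection{Fundamental groups}\label{ssec: groups}

In higher dimensions, there is room to attach more than two handlebodies to the same surface. As in the theory of group trisections \cite{AGK}, a fixed number of handlebodies suffices to produce every finitely presented group.

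\begin{proof}[Proof of Theorem \ref{thm: groups}]
\textit{The domain.} Let $\Pi$ be $S^{n-2}$ with five open balls removed. Equip $D^*\Pi$ with the form $\lambda_w$ from the proof of Lemma \ref{lem: caps}, where $w$ is a small Morse gradient field that points out of $\Pi$. This is a Weinstein domain, its Liouville form vanishes on $\Pi$, and $\partial\Pi$ consists of five Legendrian spheres. Let $T$ be a small disk cotangent bundle of $S^{n-3}$, with a Weinstein form that vanishes on the zero-section. By the Legendrian neighborhood theorem, each of the five spheres is the zero-section of a Weinstein hypersurface isomorphic to $T$.

Let $V = B \cup_{F_0} W$, which still has the hypersurface $F_1$ in its boundary. Let $F^+$ and $T^+$ be slight enlargements of $F$ and $T$. The boundary of $F^+ \times D^*\Pi$ contains five disjoint copies of $F \times T$, and the boundary of $V \times T^+$ contains one. We define $U^{2n}$ by gluing five copies of $V \times T^+$ to $F^+ \times D^*\Pi$ along these hypersurfaces. It is Weinstein up to homotopy.

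Suppose that $W$ realizes five diffeomorphisms $\phi_0, \dots, \phi_4$ of $S = S_{m,m}$. Deform the $i$th copy of $V$ as in the proof of Theorem \ref{thm: main}. It then contains a Lagrangian handlebody $H^i$ with boundary $S \subset F_1$, whose meridians are the images under $\phi_i$ of the meridians of $H_m$. At the same time, deform the form on $F^+$ by $t\,df_m$. At the end of this homotopy, $U^{2n}$ contains the closed Lagrangian
$$
L = (S \times \Pi) \cup \bigcup_{i=0}^4 (H^i \times S^{n-3}).
$$
Since $n \ge 5$, both $\Pi$ and $S^{n-3}$ are simply connected. So $\pi_1(L)$ is the quotient of $\pi_1(S)$ by the meridians of all five handlebodies. The Liouville form vanishes on $S \times \Pi$, and hence $L$ is exact.

\smallskip
\textit{The relations.} We take $\phi_0 = \mathrm{id}$, so that the quotient by the meridians of $H^0$ is $\pi_1(L_m)$. We will choose the other $\phi_i$ to be supported in the left half. The meridians of $H_m$ are normally generated by the boundaries of the disks $\delta \times [-1,1]$, where $\delta$ is a properly embedded arc in $L_m$. So $H^i$ kills the normal subgroup $R(\phi_i) \subset \pi_1(L_m)$ generated by the loops $\phi_i(\delta)\delta^{-1}$.

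If $\phi$ is a product of twists along some curves, then $R(\phi)$ is contained in the normal closure of these curves. Equality holds in the following two cases.
\begin{enumerate}
\item The map $\phi$ is the product of one twist along each curve of a disjoint collection with connected complement. For each curve, there is an arc $\delta$ that meets it once and misses the others. Then $\phi(\delta)\delta^{-1}$ is conjugate to that curve or its inverse.
\item The map $\phi$ is $\Theta = \tau_r \circ \dots \circ \tau_1$. Let $\delta_i$ be an arc that meets $c_i$ once and misses the rest of the chain. Modulo $c_{i+1}, \dots, c_r$, the loop $\Theta(\delta_i)\delta_i^{-1}$ is conjugate to $c_i^{\pm 1}$. By downward induction, $R(\Theta)$ contains $c_r, \dots, c_1$.
\end{enumerate}
We take $\phi_1 = \Theta$. The group $\pi_1(L_m)$ is free on suitably based copies of the curves of the chain. So by (2), its quotient by $R(\Theta)$ is $\pi_1(Q_d)$.

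Now let $G = \langle g_1, \dots, g_k \mid r_1, \dots, r_l \rangle$. After adding trivial relators, we can assume that $k + l = 4d$ with $d \ge 1$. Regard $Q_d$ as the complement of a disk in the boundary of a handlebody $E$ of genus $4d$. Label the free generators of $\pi_1(E)$ given by its handles as $g_1, \dots, g_k, y_1, \dots, y_l$. We consider three collections of disjoint curves in $Q_d$, each with connected complement.

The first is a complete system of meridians of $E$. The second consists of longitudes of the last $l$ handles, which represent $y_1, \dots, y_l$. For the third, slide one foot of the handle $y_j$ over the first $k$ handles along the word $r_j$, for each $j$. This gives a diffeomorphism of $E$ that fixes the disk and induces $y_j \mapsto y_j r_j$. The third collection is the image of the second under this diffeomorphism.

Let $\phi_2, \phi_3, \phi_4$ be the products of the twists along these three collections. By Theorem \ref{thm: mapping_classes}, the domain $W$ realizes all of $\phi_0, \dots, \phi_4$ when $m$ is large. By (1), the resulting Lagrangian has
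\[
\pi_1(L) \cong \langle g_1, \dots, g_k, y_1, \dots, y_l \mid y_j,\ y_j r_j \ (1 \le j \le l) \rangle \cong G. \qedhere
\]
\end{proof}

\begin{remark}
For $n = 4$, the surface $\Pi$ has free fundamental group of rank four. The same proof then gives an eight-dimensional Weinstein domain that contains, for every finitely presented group $G$, a closed exact Lagrangian with fundamental group $G \times \pi_1(\Pi)$.
\end{remark}

Our argument uses only generators of mapping class groups, because a three-manifold is swept out by a one-parameter family of surfaces. An extension to manifolds of higher dimension would seem to require their relations as well.

\begin{question}
For $n \ge 4$, is there a Weinstein domain of dimension $2n$ that contains every closed connected $n$-manifold with trivial complexified tangent bundle as an exact Lagrangian?
\end{question}

\end{document}
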